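# The Gauss circle problem for almost every convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximal order of the lattice point remainder of almost every smooth convex body of positive curvature, in every dimension $d\ge2$. It is $R^{(d-1)/2}(\log R)^{(d-1)/(2d)}$, and the constant is an explicit multiple of a power of the affine surface area. For almost every ellipsoid we lower Schmidt's exponent $d/2$ to $(d-1)/2+1/(2d+2)$, and we obtain the exponent $3/5$ in the plane.

## 1. Introduction

Let $\mathcal K$ be the set of convex bodies in $\mathbb R^d$, $d\ge2$, with $0$ in the interior and with $C^\infty$ boundary of positive Gaussian curvature $\kappa$. Put
$$E_K(R)=\#(RK\cap\mathbb Z^d)-R^d\operatorname{vol}K .$$

### Previous results

Hlawka [Hl] proved $E_K(R)=\Omega(R^{(d-1)/2})$. Nowak improved this by the factor $(\log R)^{(d-1)/(2d)}$; see [No, IKKN]. The matching estimate
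$$E_K(R)\ll_\epsilon R^{(d-1)/2+\epsilon}\tag{1}$$
is conjectured for every $K\in\mathcal K$ when $d=2$ (see [ISS]); for the disc this is Hardy's conjecture. It fails for the ball when $d\ge4$. Götze's conjecture asserts it for almost every ellipsoid [Gö, Ho, Ke, SS].

The known pointwise exponents are much larger.

| Bodies | Exponent of $R$, up to $\epsilon$ | Source |
|---|---|---|
| all $K$, $d=2$ | $131/208$ | Huxley [Hu] |
| the disc | $209/335=0.6238\ldots$ | Cen–Gao–Zhang–Zhang [CGZZ]; see also [SC] |
| the ball, $d=3$ | $55/42$, and $1.3044\ldots$ using quasi-GRH | Bellotti–Kerr [BK] |
| all $K$, $d\ge3$ | larger than $d-2$; $231/158$ for $d=3$ | Guo [Gu] |
| almost every ellipsoid | $d/2$ | Schmidt [Sc]; Jarník for diagonal forms |

The exponent $(d-1)/2$ is known on average over translations (Kendall, Hlawka) and over compact families of ellipsoids [Ho, Ke]. Kelmer [Ke] deduces it for almost every ellipsoid along a fixed, exponentially growing sequence of radii. Optimal exponents are also known for certain non-smooth bodies bounded by paraboloids [CP]. To my knowledge, (1) was not known for a single body in $\mathcal K$, in any dimension.

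### New results

We identify $K$ with its support function $h$. Then $\mathcal K$ is an open subset of $C^\infty(S^{d-1})$.

We use the standard notion of "almost every" in such a space [Ch, HSY]. A Borel set $\mathcal N$ is *Haar null* if some Borel probability measure vanishes on every translate of $\mathcal N$. Haar null sets have empty interior and are closed under countable unions. In finite dimensions they are the Lebesgue null sets.

Throughout,
$$n=d-1,\qquad \sigma=\frac{d+1}2,\qquad p=\frac{2d}{d+1},\qquad \nu=\frac{d-1}{2d}=1-\frac1p .$$
Define
$$G(x)=\frac1\pi\sum_{l\ge1}\frac{\cos 2\pi(lx-\sigma/4)}{l^{\sigma}},\qquad \Lambda(t)=\log\int_0^1e^{tG(x)}dx,$$
$$b_\pm=\frac1{\sigma\zeta(d)}\int_0^\infty\frac{\Lambda(\pm t)}{t^{1+p}}\,dt,\qquad c_\pm=\frac1\nu\big((p-1)b_\pm\big)^{1/p}.$$
These constants are positive and finite, because $1<p<2$ and $0<\Lambda(t)\ll\min(|t|,t^2)$ for $t\neq0$. Let $\operatorname{as}(K)=\int_{\partial K}\kappa^{1/(d+1)}$ be the affine surface area.

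**Theorem 1.** For every $K\in\mathcal K$ outside a Haar null set, and for both signs,
$$\limsup_{R\to\infty}\frac{\pm E_K(R)}{R^{(d-1)/2}(\log R)^{(d-1)/(2d)}}=c_\pm\operatorname{as}(K)^{(d+1)/(2d)} .$$

Thus (1) holds for almost every body, and Nowak's lower bound has the best possible order in every dimension.

Finitely many parameters already give exponents arbitrarily close to $(d-1)/2$.

**Theorem 2.** Let $m\ge5$ and $h_0\in C^\infty(S^{d-1})$. For Lebesgue almost every homogeneous polynomial $P$ of degree $m$ such that $h_0+P|_{S^{d-1}}\in\mathcal K$, the corresponding body satisfies
$$E_K(R)\ll_{K,\epsilon}R^{(d-1)/2+1/m+\epsilon}.$$
Moreover, bodies with real-analytic boundary that satisfy (1) are dense in $\mathcal K$.

**Theorem 3.** For almost every ellipsoid $K$ centred at $0$,
$$E_K(R)\ll_{K,\epsilon}R^{\frac{d-1}2+\frac1{2d+2}+\epsilon}\quad(d\ge3),\qquad E_K(R)\ll_{K,\epsilon}R^{3/5+\epsilon}\quad(d=2).$$

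Theorem 3 does not prove Götze's conjecture. It reduces the gap in the exponent from $1/2$ to at most $1/(2d+2)$. None of the theorems applies to a prescribed body such as the disc.

### Method

Our method shares its use of a second moment with the argument of Druţu and Peyerimhoff [DP] for the equidistribution of horospheres. That argument has two steps.

1. They view the lattice remainder as a function on a space of shapes and bound it by a second moment over that space.
2. They use regularity in the dilation parameter to pass from an integrated estimate to one valid at every value of that parameter.

In our problem the analogue of the second step costs a factor $R^{1/2}$, which reproduces Schmidt's exponent. We apply two similar steps to a *product of $k$ pieces of the remainder coming from separated directions*. Polynomial perturbations of the shape make the terms of such a product nearly orthogonal, and the cost drops to $R^{1/(2k)}$. The broad–narrow argument of Bourgain and Guth [BG] reduces the remainder to such products.

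This leaves only frequencies of size $R^{o(1)}$. For these we realise exactly the independent-phase model of Heath-Brown [HB] and Bleher [Bl], and apply large deviations. For ellipsoids, decoupling replaces the broad–narrow argument.

**Notation.** We write $e(x)=e^{2\pi ix}$. The letters $T,N$ denote powers of $2$, with $N\geq1$ and $T$ large, and $I_T=[T/2,4T]$. A function $h\in C^\infty(S^{d-1})$ is extended homogeneously of degree $1$. For unit vectors $\theta$ put
$$a_h(\theta)=\big|\det\big(\nabla^2h(\theta)|_{\theta^\perp}\big)\big|^{1/2},$$
and extend $a_h$ homogeneously of degree $0$. If $h\in\mathcal K$, then $a_h(\theta)=\kappa^{-1/2}$ at the point with outer normal $\theta$. Hence
$$\operatorname{as}(K)=\|a_h\|_{L^p(S^{d-1})}^p .$$

Let $\mathcal K_H$ consist of those $h\in\mathcal K$ for which $\nabla^2h(\theta)|_{\theta^\perp}\ge1/H$ on the sphere, and whose derivatives up to a sufficiently large order, depending only on $d$, are bounded there by $H$. These sets increase to $\mathcal K$ as $H\to\infty$. All implied constants may depend on $d$.

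## 2. Reduction to exponential sums

For $K\in\mathcal K$ and $|\xi|\ge1$, stationary phase ([Hl], [Hö, §7.7]) gives
$$\int_Ke(x\cdot\xi)\,dx=A(\xi)e(h(\xi))+\overline{A(-\xi)e(h(-\xi))}+O_K(|\xi|^{-d-1}).$$
Here $A$ is a finite sum of smooth homogeneous functions of degrees $-\sigma,-\sigma-1,\dots$, with leading term $(2\pi)^{-1}e(-\sigma/4)a_h(\xi)|\xi|^{-\sigma}$.

Fix an even smooth $\varphi\ge0$ of integral $1$, supported in the unit ball, and set
$$\mathcal E_T(R)=2\operatorname{Re}\sum_{v\in\mathbb Z^d\setminus0}R^\sigma A(Rv)\,\widehat\varphi(T^{-n/2}v)\,e(Rh(v)).$$
Let $R_\pm=R\pm T^{-n/2}/\min_{S^{d-1}}h$. The indicator of $RK$ lies between the mollifications, at scale $T^{-n/2}$, of the indicators of $R_-K$ and $R_+K$. Poisson summation therefore gives, for $T\le R\le2T$,
$$R_-^{n/2}\big(\mathcal E_T(R_-)-O_K(1)\big)\le E_K(R)\le R_+^{n/2}\big(\mathcal E_T(R_+)+O_K(1)\big).\tag{2}$$

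Fix a smooth radial $\Psi$ with $0\le\Psi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Inserting the weights $\Psi(v/N)-\Psi(2v/N)$ gives $\mathcal E_T=\sum_N\mathcal E_{T,N}$. By the decay of $\widehat\varphi$, the terms with
$$N>N_1:=T^{n/2+1/200}$$
contribute $O_K(1)$ in total. From now on $N\le N_1$.

Fix a smooth $w$ with $0\le w\le1$, compactly supported in $\{x:|x_i|<3x_1\ \forall i\}$, and equal to $1$ on $\{\frac12\le|x|\le2,\ |x_i|\le2x_1\ \forall i\}$. Define
$$S(R)=S_{h,N,y}(R)=\sum_{v\in\mathbb Z^d}w(v/N)\,e\big(y\cdot v/N+Rh(v)\big),$$
$$Z_h(T,N)=N^{-\sigma}\sum_U\int_{\mathbb R^d}\sup_{R\in I_T}|S_{h\circ U,N,y}(R)|\,\frac{dy}{(1+|y|)^{d+1}},$$
where $U$ runs over the signed permutation matrices.

We have $\mathcal E_{T,N}(R)=2N^{-\sigma}\operatorname{Re}\sum_v\alpha(v/N)e(Rh(v))$. The amplitude $\alpha$ is supported in $\frac12\le|x|\le2$, and its derivatives are bounded uniformly in $R,T,N$. Split $\alpha$ by a fixed conical partition of unity, and apply Fourier inversion to each piece. This gives
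$$\sup_{I_T}|\mathcal E_{T,N}|\ll_KZ_h(T,N).\tag{3}$$
All estimates for $S$ below are uniform in $y$ and apply equally to each $U$. We write them for $U=\mathrm{id}$.

Write $v=r(1,s)$, with $r=v_1\asymp N$ and $s=s(v)\in(-3,3)^n$. Put $M=\min(N,T)$, so that $M\ge N^{1/d}$. Choose a nonnegative $\chi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. For $\theta\in M^{-1}\mathbb Z^n$, let $S_\theta$ be $S$ with the extra weight $\chi(M(s(v)-\theta))$. For a cube $\tau$, let $S_\tau=\sum_{\theta\in\tau}S_\theta$. If $\tau$ has side $\delta\ge1/M$, then $S_\tau$ has $O(N^d\delta^n)$ terms.

**Lemma 4.** If $h\in\mathcal K_H$ and $T/4\le R\le8T$, then $|S_\theta(R)|\ll_HN^\sigma M^{-n/2}$.

*Proof.* If $M=N$, this is the trivial bound $O(N)$. Suppose $M=T$, and put $\lambda=N/T\geq 1$. Apply Poisson summation and substitute $v=r(1,\theta+t/T)$. Each resulting integral is over a region of $v$-volume $O(N^dT^{-n})$ and has phase
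$$r\big[RT^{-2}g(t)-z\cdot(1,\theta+t/T)\big].$$
Here $z=(z_1,z')$ runs over a translate of $\mathbb Z^d$, and
$$g(t)=T^2\big[h(1,\theta+t/T)-\nabla h(1,\theta)\cdot(1,\theta+t/T)\big].$$
The function $g$ has bounded derivatives and uniformly positive definite Hessian. Stationary phase in $t$ bounds each integral by $O(N^dT^{-n}\lambda^{-n/2})$. We use this for the $O_H(1)$ terms with $|z|$ bounded.

For large $|z|$, integrate by parts in $t$ if $|z'|\ge|z|/(20d)$. Otherwise the bracket has modulus at least $|z|/2$, and we integrate by parts in $r$. Either way the integral is $O(N^dT^{-n}(\lambda|z|)^{-d-1})$. Summing over $z$ gives $O(N^dT^{-n}\lambda^{-n/2})=O(N^\sigma T^{-n/2})$. ∎

**Lemma 5.** Let $F(R)=\sum_ic_ie(\lambda_iR)$, where $|\lambda_i|\le CN$ and $\sum|c_i|\le CT^C$. For $q\ge1$,
$$\sup_{I_T}|F|^q\ll_{C,q}N\int_{T/4}^{8T}|F(t)|^qdt+1 .$$

*Proof.* Take a Schwartz function $\phi$ with $\widehat\phi=1$ on $[-C,C]$. Then $F=F*N\phi(N\,\cdot)$, so
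$$|F(R)|^q\ll N\int|F(t)|^q|\phi(N(R-t))|\,dt.$$
The range $|R-t|\ge T/4$ contributes $O(1)$. ∎

## 3. Second moments of products

A *Fejér variable* is a real random variable $\xi$ with density $(\sin\pi x/\pi x)^2$. It satisfies
$$\mathbb E\,e(t\xi)=\max(0,1-|t|),\qquad \mathbb P(|\xi|>x)\le1/x.\tag{4}$$
Let $\Phi(v)=(v^\alpha|v|^{1-m})_{|\alpha|=m}$, and let $P_m(v)=\sum_\alpha\xi_\alpha\Phi_\alpha(v)$, with independent Fejér variables $\xi_\alpha$.

**Proposition 6.** Let $m\ge5$, $\beta>0$, $H\ge1$ and $c=1/(200d)$. For $h=h_0+\beta P_m$ and $N\le N_1$,
$$\mathbb E\big[1_{h\in\mathcal K_H}Z_h(T,N)\big]\ll_{m,\beta,H}T^{1/m}N^{-c},$$
uniformly in $h_0\in C^\infty(S^{d-1})$.

The orthogonality comes from the following count.

**Lemma 7.** Fix $\lambda>0$ and $j\ge0$ with $2j+1\le m$. Let $0<\delta\le1$. Consider tuples $(v_0,\dots,v_j)$ in $\mathbb Z^d\cap N\operatorname{supp}w$ whose slopes $s_i=s(v_i)$ lie in a given cube of side $3\delta$ and are pairwise at least $\lambda\delta$ apart. The number of these tuples for which $\sum_i\Phi(v_i)$ lies in a given ball of radius $\eta$ is
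$$\ll_{m,\lambda}\prod_{i=0}^j(1+\eta\delta^{-2i-1})(1+\eta\delta^{-2i})^n .$$

*Proof.* Split the tuples into $O(1)$ classes, so that any two tuples $(v_i),(v_i')$ in one class satisfy
$$\Delta:=\max_i|s_i-s_i'|\le\epsilon_0\delta.$$
Here $\epsilon_0$ is a small constant depending on $m,\lambda,d$. Take two counted tuples in one class.

Put $\rho=r(1+|s|^2)^{(1-m)/2}\asymp N$. The coordinates of $\Phi(v)$ are the numbers $\rho s^\alpha$ with $|\alpha|\le m$. So for every polynomial $f$ of degree at most $m$,
$$\sum_l\big(\rho_l'f(s_l')-\rho_lf(s_l)\big)\ll\eta\|f\|,\tag{5}$$
where $\|f\|$ is the largest modulus of a coefficient. Let
$$f_i(s)=\prod_{l\ne i}\frac{|s-s_l|^2}{|s_i-s_l|^2},\qquad B=\eta\delta^{-2j}.$$
Then $\|f_i\|\ll\delta^{-2j}$, $f_i(s_i)=1$ and $f_i(s_i')=1+O(\Delta/\delta)$. For $l\ne i$ we have $f_i(s_l)=0$ and $f_i(s_l')\ll\Delta^2/\delta^2$.

Apply (5) to the components of $f_i(s)(s-s_i)$, for each $i$. This gives $N\Delta\ll B+N\Delta^2/\delta$, and hence $N\Delta\ll B$ if $\epsilon_0$ is small enough. Next apply (5) to $f_0$. This gives $|\rho_0'-\rho_0|\ll B/\delta$, and so $|r_0'-r_0|\ll B/\delta$.

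Within a class there are therefore $O(1+B/\delta)$ possibilities for $r_0'$. For each of them, the integer vector $r_0's_0'$ lies within $O(B)$ of $r_0's_0$. So $v_0'$ takes $O((1+B/\delta)(1+B)^n)$ values. Fix it, and apply induction on $j$ to the remaining vectors. ∎

*Proof of Proposition 6.* We may assume that $M$ is large, since otherwise $N$ is bounded. Put
$$J=\lfloor(m-1)/2\rfloor\ge2,\qquad\delta_*=M^{-1/2-1/(8d)} .$$

**Step 1: the number of factors.** For $\delta_*<\delta\le1$, let $j=j(\delta)$ be the largest integer $j\le J$ such that
$$T\delta^{2j-1/d}\ge1.\tag{6}$$
We have
$$\delta^{-2+1/d}\le M^{1-1/(4d)},\tag{7}$$
so $j\ge1$. If $d=2$, then $\delta\ge N^{-9/16}$ and $N\le T^{101/200}$. Thus $\delta^{-7/2}\le N^{63/32}\le T$, and $j\ge2$ in that case.

**Step 2: reduction to products.** Divide $[-4,4)^n$ into half-open unit cubes. Repeatedly divide each cube into $L^n$ equal children, stopping when the side is at most $\delta_*$. Here $L$ is a large integer. For each side length $\delta>\delta_*$ that occurs, put
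$$\mathcal B_\delta=\max\ \sup_{R\in I_T}\prod_{i=0}^{j}|S_{\tau_i}(R)|^{1/(j+1)},\qquad j=j(\delta).$$
The maximum is over cubes $\tau$ of side $\delta$ and children $\tau_0,\dots,\tau_j$ of $\tau$ with pairwise disjoint closures. For $R\in I_T$,
$$|S_\tau(R)|\le3^nJ\max_{\tau'\text{ child of }\tau}|S_{\tau'}(R)|+L^n\mathcal B_\delta.\tag{8}$$
To see this, select a child with the largest $|S_{\tau'}(R)|$, and remove it and its neighbours. Do this $j$ times. At most $3^nJ$ children are removed. The contribution of each remaining child is no larger than that of any selected one, so it is at most $\mathcal B_\delta$.

Suppose $h\in\mathcal K_H$. By Lemma 4, a cube of the last generation satisfies
$$|S_\tau|\ll(M\delta_*)^nN^\sigma M^{-n/2}=N^\sigma M^{-n/(8d)}\le N^{\sigma-1/(16d)}.$$
There are at most $1+\log M/\log L$ subdivisions. Choosing $L=L(m,d)$ large and iterating (8), we obtain
$$\sup_{I_T}|S|\ll N^{1/(1000d)}\Big(N^{\sigma-1/(16d)}+\sum_\delta\mathcal B_\delta\Big).\tag{9}$$

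**Step 3: the second moment.** Let $F=\prod_{i=0}^jS_{\tau_i}$ be one of the products defining $\mathcal B_\delta$. It is a sum over $O((N^d\delta^n)^{j+1})$ tuples. Since $M$ is large, these satisfy the hypotheses of Lemma 7 with $\lambda=1/(2L)$.

By (4), $\mathbb E|F(R)|^2$ is at most the number of pairs of tuples with
$$\Big|\sum_i\Phi(v_i)-\sum_i\Phi(v_i')\Big|_\infty\le\frac1{\beta R}.$$
Let $R\asymp T$. By (6), the factors with $i<j$ in Lemma 7 are $O(1)$. Hence $\mathbb E|F(R)|^2\ll\mu\,(N^d\delta^n)^{j+1}$, where
$$\mu=(1+B/\delta)(1+B)^n,\qquad B=T^{-1}\delta^{-2j}\le\delta^{-1/d}.$$
Apply Lemma 5 on the event $h\in\mathcal K_H$, and sum over the $O(\delta^{-n})$ products. This gives
$$\mathbb E\big[1_{h\in\mathcal K_H}\mathcal B_\delta^{2j+2}\big]\ll\delta^{-n}\,TN\mu\,(N^d\delta^n)^{j+1}=N^{\sigma(2j+2)}\,\Theta N^{-j},\tag{10}$$
where $\Theta=T\mu\delta^{nj}$.

**Step 4: the size of $\Theta$.** Suppose first that $j=J$. We have $\mu\ll\delta^{-2}$ and $nJ\ge2$, so $\Theta\ll T$. Since $2J+2\ge m$, (10) and Hölder's inequality give
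$$\mathbb E[1_{h\in\mathcal K_H}\mathcal B_\delta]\ll T^{1/m}N^{\sigma-1/3}.$$

Now suppose that $j<J$. By maximality, $T<\delta^{-2j-2+1/d}$. Note that $T\mu=(T+\delta^{-2j-1})(1+B)^n$.

- If $B\le1$, this is $O(\delta^{-2j-2+1/d})$.
- If $B>1$, then $T<\delta^{-2j}$, and $T\mu\ll\delta^{-2j-1-n/d}=\delta^{-2j-2+1/d}$.

In both cases
$$\Theta\ll\delta^{(n-2)j-2+1/d}.$$
For $d\ge3$, (7) gives $\Theta\ll N^{1-1/(4d)}$. For $d=2$ we have $j\ge2$, so $\Theta\ll\delta^{-j-3/2}\le\delta^{-7j/4}\le N^{63j/64}$. Thus always $\Theta N^{-j}\ll N^{-j/(32d)}$, and (10) gives
$$\mathbb E[1_{h\in\mathcal K_H}\mathcal B_\delta]\ll N^{\sigma-1/(128d)}.$$
Insert these bounds into (9), which involves $O(\log N)$ values of $\delta$, and integrate over $y$. ∎

*Proof of Theorem 2.* Take $\beta=1$. For all $H$ and $\epsilon>0$, Proposition 6 gives
$$\mathbb E\sum_TT^{-1/m-\epsilon}\sum_{N\le N_1}1_{h\in\mathcal K_H}Z_h(T,N)<\infty.$$
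So the sum is almost surely finite. The law of the coefficients of $P_m$ is equivalent to Lebesgue measure. The first assertion now follows from (2) and (3).

For the second, let $h_0\in\mathcal K$ be the restriction of a polynomial to the sphere; such $h_0$ are dense. For each $m\ge5$, add an independent form of degree $m$, uniformly distributed in a small ball of forms. Choose the balls so small that the sum is always an entire function whose restriction lies in a prescribed neighbourhood of $h_0$ in $\mathcal K$. The boundary $\nabla h(S^{d-1})$ is then analytic. By Fubini's theorem, almost surely the first assertion holds for every $m$. This gives (1). ∎

## 4. Proof of Theorem 1

The exceptional set is Borel, because $E_K(R)$ is Borel in $h$ and right-continuous in $R$. We construct one random smooth function with the following property. After adding any fixed $h_0\in C^\infty(S^{d-1})$, almost surely the sum either lies outside $\mathcal K$ or satisfies the theorem. The law of this function then shows that the exceptional set is Haar null.

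### 4.1. High frequencies

Take the $P_m$ independent. Choose $\beta_m>0$ so that $\mathbb P(\|\beta_mP_m\|_{C^m(S^{d-1})}>2^{-m})\le2^{-m}$. Then $P=\sum_{m\ge5}\beta_mP_m$ converges almost surely in $C^\infty$.

Let $h$ be the sum of $P$ and any independent random smooth function. Condition on everything except $P_m$, and apply Proposition 6 with $H=m$. This gives
$$\mathbb E\Big[1_{h\in\mathcal K_m}\sum_{T^{2/(cm)}<N\le N_1}Z_h(T,N)\Big]\le C_mT^{-1/m},$$
where $C_m\ge1$ does not depend on the function added to $P$.

Choose $m(T)\to\infty$ so slowly that $C_{m(T)}T^{-1/m(T)}\le(\log T)^{-2}$ for large $T$. Let $N_0=N_0(T)$ be the least power of $2$ that is at least $T^{2/(cm(T))}$. Then
$$\log T\le N_0=T^{o(1)}.$$
The series $\sum_T(\log T)^{-2}$ converges, since $T$ runs over powers of $2$. Hence, almost surely on the event $h\in\mathcal K$,
$$\sum_{N_0<N\le N_1}Z_h(T,N)\to0.\tag{11}$$

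### 4.2. Low frequencies

The letter $u$ now denotes a primitive vector of $\mathbb Z^d$. Enumerate these vectors in order of nondecreasing length, and put
$$\psi_u(v)=\frac{u\cdot v}{|u|^2}\,\Psi\Big(4|u|^2\Big(\frac v{|v|}-\frac u{|u|}\Big)\Big).$$
This function is linear near $u$, and $\psi_u(u)=1$. It vanishes near every earlier vector $u'$, because the directions of $u$ and $u'$ are at least $1/(|u||u'|)\geq|u|^{-2}$ apart. Also $\|\psi_u\|_{C^k(S^{d-1})}\ll_k|u|^{2k}$.

Let $\omega(T)=\log(2N_0)/\log T$, which tends to $0$, and define
$$\gamma_u=\sup\big\{T^{-\sqrt{\omega(T)}}:\ 2N_0(T)\ge|u|\big\}.$$
Then $\gamma_u\ge T^{-o(1)}$ uniformly for $|u|\le2N_0(T)$. Each number in the supremum is at most $|u|^{-1/\sqrt{\omega(T)}}$, and the admissible $T$ tend to infinity with $|u|$. So $\gamma_u$ decays faster than every power of $|u|$.

Our random function is
$$h=h_0+P+\sum_u\gamma_u\xi_u\psi_u,$$
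with new independent Fejér variables $\xi_u$. By (4), almost surely $|\xi_u|\le|u|^{d+1}$ for all but finitely many $u$, so the series converges in $C^\infty$. The law of $h-h_0$ does not depend on $h_0$.

Let $\mathcal F_u$ be the $\sigma$-algebra generated by $P$ and the $\xi_{u'}$ with $u'$ earlier than $u$. By the properties of the $\psi_u$, both $h(u)-\gamma_u\xi_u$ and $a_h(u)$ are $\mathcal F_u$-measurable. So is $h(u')$ for each earlier $u'$. By (4),
$$\mathbb E\big[e(th(u))\mid\mathcal F_u\big]=0\qquad\text{if }|t|\ge1/\gamma_u.\tag{12}$$
In particular, for $R\in I_T$ and $|u|\le2N_0$, the phase $Rh(u)\bmod1$ is uniform and independent of $\mathcal F_u$.

For a bounded function $a$ on the primitive vectors, set
$$X_T(R;a)=\sum_{|u|\le2N_0}\frac{a(u)}{|u|^\sigma}G_u(Rh(u)),\qquad G_u(x)=\frac1\pi\sum_{l\ge1}\Psi\Big(\frac{lu}{N_0}\Big)\frac{\cos2\pi(lx-\sigma/4)}{l^\sigma}.$$
The $G_u$ are uniformly bounded and have mean zero.

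In $\sum_{N\le N_0}\mathcal E_{T,N}$, replace $A$ by its leading term and $\widehat\varphi$ by $1$. The error is $O_K(N_0^{d+1}T^{-1/2})$. Writing $v=lu$ and using (3) and (11), we find that almost surely on the event $h\in\mathcal K$,
$$\mathcal E_T(R)=X_T(R;a_h)+O_h(1)\qquad(R\in I_T).\tag{13}$$

We also have $\partial_RX_T(R;a)\ll_h\|a\|_\infty N_0^d$. So, up to a bounded error, suprema over $I_T$ may be taken over the grid $I_T\cap N_0^{-d}\mathbb Z$, which has $T^{1+o(1)}$ points.

### 4.3. Large deviations

Write $\ell=\log T$.

**Lemma 8.** Let $g>0$ be a fixed continuous function on the sphere, extended homogeneously of degree $0$. Almost surely
$$\ell^{-\nu}\sup_R\big(\pm X_T(R;g)\big)\to c_\pm\|g\|_{L^p(S^{d-1})},$$
whether the supremum is over $I_T$ or over $[T+1,2T-1]$.

*Proof.* We treat the plus sign; the other is identical. The law of $X_T=X_T(R;g)$ is the same for all $R\in I_T$. Let $\Lambda_u(t)=\log\int_0^1e^{tG_u}$. By independence, and since $1-\nu=\sigma/d$,
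$$\frac1\ell\log\mathbb E\,e^{t\ell^{1-\nu}X_T}=\frac1\ell\sum_{|u|\le2N_0}\Lambda_u\big(tg(u)|\ell^{-1/d}u|^{-\sigma}\big)\longrightarrow\frac1{\zeta(d)}\int_{\mathbb R^d}\Lambda\big(tg(x)|x|^{-\sigma}\big)dx.$$

To justify the limit, fix $\epsilon>0$. On the range $\epsilon\le|\ell^{-1/d}u|\le1/\epsilon$ we have $G_u\to G$ uniformly, because $N_0\ge\ell$. The primitive vectors are equidistributed there with density $1/\zeta(d)$. The two remaining ranges contribute $O_{t,g}(\epsilon^{n/2}+\epsilon)$, because $0\le\Lambda_u(y)\ll\min(|y|,y^2)$.

In polar coordinates the limit equals $b_\pm\|g\|_p^p|t|^p$, where $\pm$ is the sign of $t$. This function is finite and differentiable on $\mathbb R$. By the Gärtner–Ellis theorem [DZ, Theorem 2.3.6], $\ell^{-\nu}X_T$ therefore satisfies a large deviation principle at speed $\ell$, whose rate is the Legendre transform of this limit. Thus, for $x>0$,
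$$\mathbb P(X_T>x\ell^\nu)=T^{-(x/x_*)^{1/\nu}+o(1)},\qquad x_*=c_+\|g\|_p.\tag{14}$$
For $x>x_*$, a union bound over the grid and the Borel–Cantelli lemma give the upper bound.

Now let $0<x<x_*$. Choose $\epsilon>0$ with $(x/x_*)^{1/\nu}<1-4\epsilon$, and consider the radii
$$\mathcal R=\{T+iT^\epsilon:1\le i\le T^{1-2\epsilon}\}\subset[T+1,2T-1].$$

We detect large values by a polynomial. For large $T$ we have $|X_T|\le V:=N_0^d$. Put $D=\lceil4V^2\ell\rceil$. For $|y|\le V$, let $\Pi(y)$ be the probability that a binomial variable with $D$ trials and success probability $\frac12+\frac y{2V}$ is at least $D\big(\frac12+\frac{x\ell^\nu-1}{2V}\big)$. Then $\Pi$ is a polynomial of degree at most $D$, with values in $[0,1]$ on $[-V,V]$. On this interval, Hoeffding's inequality gives
$$\Pi(y)\ge\tfrac12\ \text{ if }y\ge x\ell^\nu,\qquad \Pi(y)\le T^{-2}\ \text{ if }y\le x\ell^\nu-2.$$

The variable $Y_R=\Pi(X_T(R;g))$ is a linear combination, with deterministic coefficients, of characters $e(\sum_uk_uRh(u))$ with $|k_u|\le2N_0D=T^{o(1)}$. Let $R\ne R'$ lie in $\mathcal R$, and let $(k,k')\ne(0,0)$ be integers of this size.

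- If $k+k'=0$, then $|kR+k'R'|\ge T^\epsilon$.
- If $k+k'\ne0$, then $|kR+k'R'|\ge T/2$.

In both cases $|kR+k'R'|\ge1/\gamma_u$ for all $|u|\leq 2N_0$. Expand $Y_RY_{R'}$, and apply (12) at the last $u$ for which $(k_u,k_u')\ne(0,0)$. Only the product of the constant terms survives. Hence the $Y_R$ are pairwise uncorrelated.

Let $Y=\sum_{R\in\mathcal R}Y_R$. Then $\operatorname{Var}Y\le\mathbb EY$, and (14) gives $\mathbb EY\ge T^\epsilon$. By Chebyshev's inequality, $\mathbb P(Y<1)\ll T^{-\epsilon}$. If $Y\ge1$, then some $R\in\mathcal R$ has $Y_R>T^{-2}$, and so $X_T(R;g)>x\ell^\nu-2$. The Borel–Cantelli lemma gives the lower bound. ∎

### 4.4. Conclusion

It remains to replace $g$ by the random function $a_h$. Fix $g$ and $\epsilon>0$. Let $\tilde a(u)=a_h(u)-g(u)$ if this has modulus at most $\epsilon$, and let $\tilde a(u)=0$ otherwise. Since $\tilde a(u)$ is $\mathcal F_u$-measurable, the terms of $X_T(R;\tilde a)$ are martingale differences.

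The terms with $|u|\le\ell^{1/d}$ contribute $O(\epsilon\ell^\nu)$. The other terms have deterministic bounds whose squares sum to $O(\epsilon^2\ell^{-1/d})$. Since $2\nu+1/d=1$, Azuma's inequality gives
$$\mathbb P\big(|X_T(R;\tilde a)|>C\epsilon\ell^\nu\big)\le T^{-2}$$
for a suitable $C=C(d)$. A union bound over the grid shows that, almost surely,
$$\limsup_T\ \ell^{-\nu}\sup_{R\in I_T}|X_T(R;\tilde a)|\le C\epsilon.$$

Almost surely, this estimate and Lemma 8 hold for all rational $\epsilon>0$ and all $g$ in a countable dense set of positive continuous functions. If $h\in\mathcal K$, choose $g$ with $\|a_h-g\|_\infty\le\epsilon$, so that $a_h=g+\tilde a$. Letting $\epsilon\to0$ shows that the conclusion of Lemma 8 holds with $a_h$ in place of $g$. Theorem 1 now follows from (13), (2) and $\|a_h\|_p=\operatorname{as}(K)^{1/p}$. ∎

## 5. Proof of Theorem 3

Centred ellipsoids have support functions $h_Q(v)=(v^{\mathsf T}Qv)^{1/2}$, with $Q$ positive definite. Fix a smooth weight $W(Q)$ with $0\le W\le1$, compactly supported in the positive definite cone. On its support $h_Q\in\mathcal K_H$ for some $H$.

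In this section, norms and Fourier transforms are taken in the variable $Q$, with the pairing $\langle Q,\Xi\rangle=\operatorname{tr}Q\Xi$ on symmetric matrices. We assume $T/4\le R\le8T$ and put $q=2d+2$. Constants may depend on $W$ and $\epsilon$.

The next lemma is a local substitute for the Rogers–Schmidt second moment bound used in [DP].

**Lemma 9.** For coefficients $c_v$ supported in $\mathbb Z^d\cap N\operatorname{supp}w$,
$$\Big\|W\sum_vc_ve(Rh_Q(v))\Big\|_2^2\ll\sum_v|c_v|^2.$$

*Proof.* All $Q$-derivatives of $h_Q(v)-h_Q(v')$ are $O(|v-v'|)$. Put $\Xi=2\nabla_Qh_Q(v)=vv^{\mathsf T}/h_Q(v)$. The vector $v$ is recovered from $\Xi$ by
$$v=\big(\langle Q,\Xi\rangle/\Xi_{11}\big)^{1/2}\,\Xi e_1,$$
which is smooth and homogeneous of degree $1$ in the relevant region. So the gradient of $h_Q(v)-h_Q(v')$ has size $\gg|v-v'|$. Integration by parts bounds the $(v,v')$ integral by $O((1+R|v-v'|)^{-d-1})$. Schur's test completes the proof. ∎

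We use the decoupling theorem of Guo and Zhang [GZ] for the quadratic Parsell–Vinogradov manifold, at the exponent $q=2(n+2)$; see [GZK] for the Fourier support formulation. It states the following. Let $\tau$ run over the cubes of side $\lambda$ in a partition of $[0,1)^n$. Suppose $f_\tau$, a function on $\mathbb R^n\times\operatorname{Sym}_n(\mathbb R)$, has Fourier support in
$$\{(t,Y):\operatorname{dist}(t,\tau)\ll\lambda,\ |Y-tt^{\mathsf T}|\ll\lambda^2\}.$$
Then
$$\Big\|\sum f_\tau\Big\|_q^q\ll\lambda^{-n(q/2-1)-\epsilon}\sum\|f_\tau\|_q^q.\tag{15}$$

We pass to the cone by the iteration of Pramanik and Seeger [PS], as in [BD].

**Lemma 10.** Let $\tau$ run over the dyadic cubes of side $\delta\leq 1$ in $[-4,4)^n$. Suppose $F_\tau$ has Fourier support in
$$\left\{r\begin{pmatrix}1&s^{\mathsf T}\\ s&ss^{\mathsf T}+Y\end{pmatrix}:\ r\asymp1,\ s\in3\tau,\ |Y|\le\delta^2\right\}.$$
Then $\|\sum F_\tau\|_q^q\ll\delta^{-n(q/2-1)-\epsilon}\sum\|F_\tau\|_q^q$.

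*Proof.* Take a dyadic $\lambda\asymp\delta^\epsilon$. Use smooth Fourier multipliers in the entry $r$, followed by a dilation. At a cost $\lambda^{-O(1)}$, this lets us assume $|r-1|\le\lambda^2$.

Consider the sum of the $F_\tau$ over a dyadic cube of side $\rho\ge\delta/\lambda$ with corner $s_0$. Let $L$ be the linear map with $L(1,s)=(1,(s-s_0)/\rho)$. The linear change of frequency $\Xi\mapsto L\Xi L^{\mathsf T}$ sends $(r,s,Y)$ to $(r,(s-s_0)/\rho,Y/\rho^2)$.

In the new coordinates, the off-diagonal block is $t=s+O(\lambda^2)$, and the lower block is $tt^{\mathsf T}+O(\lambda^2)$. Freeze the variable dual to $r$, apply (15), and integrate over that variable. This splits the cube into cubes of side $\lambda\rho$, at a cost $O(\lambda^{-n(q/2-1)-\epsilon})$.

After $O(1/\epsilon)$ iterations the side is less than $\delta/\lambda$. Hölder's inequality finishes the decomposition, at a cost $\lambda^{-O(1)}$. Since $\epsilon$ is arbitrary, the lemma follows. ∎

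**Fourier supports.** For $v=r(1,s)$ we have $e(Rh_Q(v))=e(Rr\sqrt x)$, where $x=\langle Q,(1,s)(1,s)^{\mathsf T}\rangle$. On the support of $W$, the variable $x$ stays in a compact subinterval of $(0,\infty)$.

Insert a smooth cutoff in $x$ and apply Fourier inversion in this one variable. By integration by parts, only frequencies $\lambda\asymp TN$ contribute, up to an error $O(T^{-A})$ for every $A$. Also truncate $\widehat W$ smoothly at radius $T^\epsilon$. It follows that, up to an error $O(T^{-A})$ in $L^q$, the function $We(Rh_Q(v))$ has Fourier support within distance $T^\epsilon$ of the segment
$$\{\lambda(1,s)(1,s)^{\mathsf T}:\lambda\asymp TN\}.$$
After rescaling by $TN$, Lemma 10 therefore applies whenever $\delta\ge T^\epsilon(TN)^{-1/2}$.

**General $d$.** Since $M\le(TN)^{1/2}$, we may take $\delta\asymp T^\epsilon/M$. Then use Hölder's inequality to reach the individual $S_\theta$. (If $T^\epsilon/M\geq1$, Hölder's inequality alone suffices.) Lemmas 4 and 9 give
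$$\begin{aligned}\|WS(R)\|_q^q&\ll T^{O(\epsilon)}M^{n(q/2-1)}\sum_\theta\|WS_\theta\|_\infty^{q-2}\|WS_\theta\|_2^2+1\\&\ll T^{O(\epsilon)}M^{n(q/2-1)}\big(N^\sigma M^{-n/2}\big)^{q-2}N^d=T^{O(\epsilon)}N^{\sigma q-1}.\end{aligned}$$
Taking the supremum over $R$ by Lemma 5 costs a factor $TN$. Hence
$$\|WZ_{h_Q}(T,N)\|_q\ll T^{1/q+O(\epsilon)}.\tag{16}$$

**The case $d=2$.** Here $q=6$. Under the hypotheses of Lemma 10, the cone decoupling theorem of Bourgain and Demeter [BD, Theorem 1.2] gives the stronger bound
$$\Big\|\sum F_\tau\Big\|_6^2\ll\delta^{-\epsilon}\sum\|F_\tau\|_6^2.$$
Take $\delta\asymp T^\epsilon(TN)^{-1/2}$, and split $S$ sharply according to the interval $\tau$ that contains $s(v)$. Let $n_\tau$ be the number of terms in a piece. By Lemma 9 and the trivial bound, that piece, multiplied by $W$, has $L^6$ norm $O(n_\tau^{5/6})$.

Two vectors in the same piece satisfy $|\det(v,v')|\ll\delta N^2$. Fix $v$ and let $g=\gcd(v_1,v_2)$. The determinant takes $O(1+\delta N^2/g)$ values, each for $O(g)$ vectors $v'$. Summing over $v$ gives
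$$\sum n_\tau^2\ll N^2\log(2N)+\delta N^4.$$
By Hölder's inequality, $(\sum n_\tau^{5/3})^3\le(\sum n_\tau)(\sum n_\tau^2)^2$. Therefore
$$\|WS(R)\|_6^6\ll T^{O(\epsilon)}N^6(1+N^3/T).$$
Lemma 5 now gives $\|WZ_{h_Q}(T,N)\|_6^6\ll T^{O(\epsilon)}(TN^{-2}+N)$. This is $O(T^{3/5+O(\epsilon)})$ for $T^{1/5}\le N\le N_1$. For $N<T^{1/5}$ we use the trivial bound $Z_{h_Q}(T,N)\ll N^{1/2}$. In both ranges
$$\|WZ_{h_Q}(T,N)\|_6\ll T^{1/10+O(\epsilon)}.\tag{17}$$

Finally, sum (16) or (17) over the $O(\log T)$ values of $N$. Apply Markov's inequality and the Borel–Cantelli lemma over dyadic $T$. Together with (2) and (3), this proves the stated bounds for almost every $Q$ with $W(Q)>0$. Countably many weights $W$ cover the positive definite cone. ∎
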